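\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cP}{\mathcal P}
\newcommand{\Kab}{K_S^{\mathrm{ab}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

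\begin{document}
\title[Bounded ranks in abelian towers]{Mordell--Weil ranks are bounded in abelian towers of complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over the function field $K$ of a complex curve. We prove that the rank of $A$ is bounded over the abelian extensions of $K$ unramified outside a fixed finite set. In particular, every non-isotrivial elliptic curve over $\CC(t)$ has a finitely generated group of points over $\bigcup_n\CC(t^{1/n})$. This answers a question of Silverman and, for abelian towers in characteristic zero, a question of Ellenberg. We also prove that every simple factor of the primitive part of the Jacobian of a cyclic cover of large degree $n$, with fixed base and branch locus, has dimension greater than $(\log n)^{1/4}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective curve over $\CC$, let $K=\CC(C)$, and let $S\subset C$ be a finite set. Write $\Kab$ for the maximal abelian extension of $K$ unramified outside $S$. For $C=\mathbb P^1$ and $S=\{0,\infty\}$ this is $\bigcup_n\CC(t^{1/n})$.

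Let $A/K$ be an abelian variety and $L/K$ a finite extension. By the Lang--N\'eron theorem, the quotient of $A(L)$ by the complex points of the $L/\CC$-trace is finitely generated. We call its rank the \emph{rank of $A$ over $L$}.

\begin{mainthm}\label{A}
Let $A$ be any abelian variety over $K$.
\begin{enumerate}
\item There is a finite extension $L\subset\Kab$ of $K$ with $A(\Kab)\otimes\QQ=A(L)\otimes\QQ$. In particular, the rank of $A$ is bounded over the finite subextensions of $\Kab$.
\item If $A$ has no nonzero constant abelian subvariety over $\Kab$, then $A(\Kab)$ is finitely generated.
\end{enumerate}
\end{mainthm}

This is a geometric analogue of Mazur's finite generation conjecture for cyclotomic towers. For constant $A$ we prove more. The \emph{primitive part} of the Jacobian of a connected cyclic cover $C'\to C$ is the abelian subvariety whose first homology is the sum of the eigenspaces for the faithful characters of the covering group.

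\begin{mainthm}\label{B}
There is an integer $n_0=n_0(C,S)$ with the following property. If $C'\to C$ is a connected cyclic cover of degree $n\ge n_0$, unramified outside $S$, then every nonzero abelian subvariety of the primitive part of $\Jac C'$ has dimension greater than $(\log n)^{1/4}$.
\end{mainthm}

The Jacobian of an abelian cover is isogenous to the product of the primitive parts for its cyclic subcovers. So, up to isogeny, only finitely many abelian varieties of a given dimension occur in the Jacobians of the abelian covers of $C$ unramified outside $S$, and they occur with bounded multiplicity. By the Lefschetz principle, both theorems hold over any algebraically closed field of characteristic zero.

\subsection*{Previous results}
Ogg's bound \cite{Ogg} for the rank over $L$ is linear in $[L:K]$. Silverman \cite{Sil}, Ellenberg \cite{Ell}, Pacheco \cite{Pac} and P\'al \cite{Pal} improved it, chiefly by using the Galois group of a constant field that is not algebraically closed. Over $\CC$ their bounds remain linear. Silverman \cite[\S1]{Sil} asked whether the rank can go to infinity in an unramified abelian tower, even with a number field of constants. Ellenberg \cite{Ell} asked whether it is bounded in $p$-adic Lie towers, such as $\CC(t^{1/p^\infty})$.

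Boundedness was known in two kinds of situation. In the tower $\CC(t^{1/n})$ it was proved for special families: Delsarte surfaces (Shioda \cite{Shi}), elliptic surfaces with restricted singular fibres (Stiller \cite{Sti}, Fastenberg \cite{Fas}), and certain surfaces dominated by products of curves (Ulmer \cite{U13}, Berger \cite{Ber}). In a $\ZZ_p$-tower with $p$ large, it was proved under a largeness hypothesis for the Galois action on a Selmer group. This is due to Ellenberg \cite{Ell} for elliptic curves, who verified the hypothesis for sufficiently general elliptic K3 surfaces, and to Pacheco \cite{Pac} for abelian varieties. Theorem~\ref{A}(1) has no hypothesis on $A$ and treats all abelian towers with fixed branch locus at once.

Finiteness of the factors of bounded dimension was known for Fermat curves (Koblitz--Rohrlich \cite{KR}, Aoki \cite{Aok}; see also \cite{U07}) and for superelliptic curves $y^n=f(x)$ with $f$ fixed (Occhipinti--Ulmer \cite{OU}).

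Theorem~\ref{A} fails in positive characteristic \cite{Shi,U02}. It also fails for general $p$-adic Lie towers, since the elliptic curve $X_0(11)$ occurs with unbounded multiplicity in the Jacobians of the curves $X(11p^m)$. Our bound depends on $A$, and we do not address whether the ranks of all elliptic curves over $\CC(t)$ are bounded.

\subsection*{The method}
Suppose that a character $\chi$ of large order $n$ occurs in $A(\Kab)\otimes\CC$. Then so do all its conjugates. We reduce modulo a prime $p\nmid n$ of size about $(\log n)^2$. The cohomology class of a point lies in the Hodge filtration and is fixed by the divided Frobenius. Its components for $\chi^p,\chi^{p^2},\dots$ therefore form an infinite \emph{chain} inside the Hodge filtration, and a form of the Manin map is nonzero on many terms of this chain.

For each character, the spaces of chains of length $m$ decrease with $m$ and have small dimension. So at most steps $m$, and for most powers of $\chi$, no dimension is lost. We show that this forces the Manin map to vanish at step $m$ for most of the conjugates of $\chi$. The reason is that the powers of $\chi$ fill out one-parameter families, either real lines of local exponents or curves in $\Jac C$, and Frobenius stretches these families by a factor $p$.

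The divided Frobenius is that of Deligne--Illusie \cite{DI} and Faltings \cite{Fal}. The Manin map comes from \cite{Man}, and its reduction was studied by Buium--Voloch \cite{BV}. Costa--Sert\"oz \cite{CS} use Frobenius and the Hodge filtration to bound the Picard numbers of individual varieties. Varying Frobenius in a family of twists is in the spirit of Dwork \cite{Dw} and Pink--Roessler \cite{PR}.

Sections \ref{chains}--\ref{jacobian} prove a counting theorem in characteristic $p$. Sections \ref{crystals}--\ref{proofA} deduce the main theorems from it.

\section{Chains in characteristic $p$}\label{chains}

In Sections \ref{chains}--\ref{jacobian}, $C$ is a smooth connected projective curve of genus $g$ over $k=\overline{\mathbb F}_p$, and $S$ is a reduced divisor of degree $s\ge0$. Put $\Omega=\Omega^1_C(S)$. We write $\|x\|$ for the distance from $x$ to $\ZZ$, and $D_P$ for the coefficient of a divisor $D$ at $P$.

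Let $H$ be a vector bundle of rank $h$ with a connection $\nabla:H\to H\otimes\Omega$. Let $E\subset H$ be a subbundle and put $Q=H/E$. Consider the complexes in degrees $0,1$
\[
\cF=[E\to H\otimes\Omega]\ \overset{\iota}{\hookrightarrow}\ \cR=[H\to H\otimes\Omega].
\]
Call a divisor $B$ \emph{admissible} if its coefficients outside $S$ are divisible by $p$. Then $\cF(B)$ and $\cR(B)$ are complexes under $\nabla$, and there is an exact sequence
\begin{equation}\label{les}
H^0(Q(B))\to\HH^1(\cF(B))\overset{\iota}{\to}\HH^1(\cR(B))\to H^1(Q(B)).
\end{equation}
Let $r$ be an upper bound for $\dim\HH^1(\cF(B))$ over the admissible $B$ with $-s\le\deg B\le0$.

Fix a finite affine open cover of $C$. Let $\check\cF$ and $\check\cR$ be the total complexes of the sheaf \v Cech resolutions; their terms are quasi-coherent. We assume given the following data.
\begin{itemize}
\item A map of complexes $\varphi:\check\cF\to\check\cR$ that is $p$-linear on each term: $\varphi(fx)=f^p\varphi(x)$ for $f\in\cO_C$. It extends to maps $\check\cF(B)\to\check\cR(pB)$.
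\item A line bundle $T$ of degree at most $t$, where $t\ge1$ is an integer, and a $k(C)^p$-linear map $\mu$ from rational sections of $H\otimes\Omega$ to rational sections of some $T^{\oplus a}$. We require that $\mu$ kills $\nabla e$ for every rational section $e$ of $E$, and maps $(H\otimes\Omega)(B)$ into $T(B)^{\oplus a}$ for admissible $B$. It then induces $\mu:\HH^1(\cF(B))\to H^0(T(B))^{\oplus a}$.
\item A cyclic subgroup $\Gamma$, of order $n$ prime to $p$, of the group
\[
\{\QQ\text{-divisors of degree $0$, integral outside }S\}/\{\operatorname{div}f: f\in k(C)^\times\}.
\]
\end{itemize}
We also assume one of the following two conditions.
\begin{itemize}
\item[(N)] $H^0(Q\otimes L)=0$ for every line bundle $L$ of degree $\le0$.
\item[(C)] The triple $(H,\nabla,E)$ is constant, $T=\Omega$, and $\mu$ is the projection to $Q\otimes\Omega$. Moreover, the generators of $\Gamma$ have a non-integral coefficient at every point of $S$.
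\end{itemize}

Let $D$ represent a nonzero $\gamma\in\Gamma$. For $j\ge1$ put $D_j=\fl{p^jD}$. These divisors are admissible and satisfy $pD_j\le D_{j+1}$. A \emph{chain of length $m$} at $D$ is a sequence
\[
v_j\in\HH^1(\cF(D_j))\quad(1\le j\le m),\qquad \iota v_{j+1}=\varphi v_j\ \text{ in }\HH^1(\cR(D_{j+1})).
\]
Under either condition $H^0(Q(D_j))=0$; in case (C) this holds because $p^j\gamma\neq0$. By \eqref{les}, a chain is determined by $v_1$. Hence the chains form vector spaces
\[
V_1(D)\supset V_2(D)\supset\cdots,\qquad \dim V_1(D)\le r.
\]
Say that $\gamma$ \emph{drops at $m$} if $V_m(D)\neq V_{m-1}(D)$. Say that $\gamma$ is \emph{visible at $m$} if some chain of length $m$ has $\mu(v_m)\ne0$. Neither property depends on the representative $D$.

\begin{theorem}\label{count}
Fix $g,s,t$ and $c>0$. Let $n$ be sufficiently large and put $\ell=\log n$. Suppose that $\ell^2\le p\le2\ell^2$ and $h,r\le c\,\ell^{1/4}$. Then the number of pairs $(\gamma,m)$, where $2\le m\le\ell^{0.9}$ and $\gamma$ is a generator of $\Gamma$ visible at $m$, is $O(n\ell^{0.6})$.
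\end{theorem}

In the theorem and its proof, all estimates depend only on $g,s,t,c$. Put
\[
b=\lceil\ell^{0.3}\rceil,\qquad \eps=1/(2b),
\]
and let $d_m$ be the number of nonzero elements of $\Gamma$ that drop at $m$.

\begin{proposition}\label{key}
For $2\le m\le\ell^{0.9}$, the number of generators visible at $m$ is $O(d_m/\eps+\eps n)$.
\end{proposition}

Since $\sum_m d_m\le rn$, summing over $m$ gives the bound $O(n\ell^{0.55}+n\ell^{0.6})$, and hence Theorem~\ref{count}.

To prove the proposition, fix $m$. For a $\QQ$-divisor $\Delta$ of degree zero, let $|\Delta|$ be the degree of its positive part $\Delta^+$. Call $\Delta$ \emph{small} if it is nonzero, it is supported on $S$, its class lies in $\Gamma$, and $p^m|\Delta|\le\eps$. The proof depends on whether a small divisor exists.

\section{The case of a small divisor}\label{lines}

We use the following count, which is immediate because the image of $\lambda$ is a finite subgroup of $\mathbb R/\ZZ$.

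\begin{lemma}\label{bohr}
Let $\lambda:\Gamma\to\mathbb R/\ZZ$ be a homomorphism and $\eta>0$. At most $2\eta n$ elements satisfy $0<\|\lambda(\gamma)\|\le\eta$. If at least one does, then at most $3\eta n$ elements satisfy $\|\lambda(\gamma)\|\le\eta$.\qed
\end{lemma}

Suppose that $\Delta$ is small. Replacing it by a multiple, we may assume that $\delta=p^m\Delta$ satisfies $\eps/2<|\delta|\le\eps$. Let $S^+$ and $S^-$ be the sets where $\Delta$ is positive and negative. Put $N=4(t+1)b$, so that $N\eps=2t+2$.

Consider the following conditions on a generator $\gamma=[D]$.
\begin{enumerate}
\item[(a)] For $|i|\le2N$, the class of $D+i\Delta$ is nonzero and does not drop at $m$.
\item[(b)] For $|i|\le2N$, the divisor $\fl{p^{m-1}(D+i\Delta)}$ is independent of $i$.
\item[(c)] In case (C), $\|p^mD_P\|>(4t+5)\eps$ for every $P\in S$.
\item[(d)] $\|p^{m-1}\sum_{P\in S^+}D_P\|>(2t+3)/p$.
\end{enumerate}
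Condition (a) fails for at most $(4N+1)(d_m+1)$ elements. If (b) fails, then $\|p^{m-1}D_P\|\le2N\eps/p$ for some $P$ with $\Delta_P\ne0$. So (b) and (d) fail for $O(n/p)$ elements by the second part of Lemma~\ref{bohr}, where $\Delta$ supplies the required element. By the first part, (c) fails for $O(\eps n)$ generators.

It therefore suffices to show that a generator satisfying (a)--(d) is not visible at $m$. Take a chain $(v_1,\dots,v_m)$ at $D$, and put
\[
B_i=p^mD+i\delta\qquad(|i|\le2N).
\]
By (b), the sequence $(v_1,\dots,v_{m-1})$ is a chain at each $D+i\Delta$. By (a), it extends by an element $w_i\in\HH^1(\cF(\fl{B_i}))$, and $w_0=v_m$. Put $\omega_i=\mu(w_i)$. We will show that
\begin{equation}\label{const}
\omega_i=\omega_{i+1}\qquad(0\le i<N).
\end{equation}
Granting this, the components of $\omega_0=\omega_N$ are sections of $T(\min(\fl{B_0},\fl{B_N}))$. This line bundle has degree at most $t-N|\delta|<0$. So $\mu(v_m)=0$, as required.

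To prove \eqref{const}, consider the admissible divisor $G_i=\max(\fl{B_i},\fl{B_{i+1}})$. Since $G_i\le B_i+\delta^+$, its degree is at most $\eps$, and hence at most $0$. The elements $w_i$ and $w_{i+1}$ have the same image $\varphi v_{m-1}$ in $\HH^1(\cR(G_i))$. By \eqref{les}, their difference in $\HH^1(\cF(G_i))$ comes from $H^0(Q(G_i))$. In case (N) this group is zero, and we are done.

In case (C), the group is zero unless $G_i=-\operatorname{div}u$ for a function $u$. We then call $i$ a \emph{crossing}, and we have
\begin{equation}\label{jump}
\omega_{i+1}-\omega_i=q\otimes du
\end{equation}
for a constant section $q$ of $Q$. At a crossing, $B_i+\delta^+-G_i$ is effective of degree at most $\eps$. Therefore
\begin{equation}\label{near}
|(B_i-G_i)_P|\le\eps\quad\text{for all }P.
\end{equation}

Two crossings $i<i'$ have $G_i\ne G_{i'}$. Otherwise $B_{i+1}\ge G_i$ on $S^+$, and $B_{i+1}\ge B_{i'}\ge G_{i'}=G_i$ elsewhere. Comparing degrees gives $B_{i+1}=G_i$, contrary to (a). Now \eqref{near} gives $1\le(i'-i+2)\eps$, so $i'-i>b$.

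Let $i$ be a crossing with $0\le i<N$. By the preceding paragraph,
\[
\omega_i=\omega_{i-b},\qquad\omega_{i+1}=\omega_{i+b}.
\]
By (c) and \eqref{near}, every $P\in S$ satisfies $N|\delta_P|>(4t+4)\eps$, that is, $b|\delta_P|>\eps$. Consequently $S=S^+\sqcup S^-$, and we have $B_{i-b}<G_i$ at each point of $S^+$ and $B_{i+b}<G_i$ at each point of $S^-$.

Both $\omega_i/u$ and $\omega_{i+1}/u$ are sections of $Q\otimes\Omega$. We have just shown that the first has no pole on $S^+$ and that the second has poles only on $S^+$. For each of them the sum of the residues over $S^+$ is therefore zero, using the residue theorem for the second. By \eqref{jump},
\[
q\cdot\sum_{P\in S^+}(G_i)_P=0.
\]
The integer in this formula differs from $p^m\sum_{P\in S^+}D_P$ by at most $(N+s)\eps\le2t+3$. By (d), it is prime to $p$. Hence $q=0$. This proves \eqref{const}, and Proposition~\ref{key} when a small divisor exists.

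\section{The case of no small divisor}\label{jacobian}

\subsection{Degree estimates}
In this subsection $g\ge1$. Let $J=\Pic^0(C)$, let $\Theta$ be its theta class, and let $\cP$ be the Poincar\'e bundle on $C\times J$, trivial along $\{x_0\}\times J$. Degrees of subvarieties of $J$ are taken with respect to $\Theta$. Let $F$ be the absolute Frobenius of $C$. For $\cK\in D^b_{\mathrm{coh}}(C)$, let $\rho(\cK)$ be the sum of the ranks of its cohomology sheaves.

Given a nonconstant map $\alpha:Z\to J$ from a smooth connected projective curve, put
\[
\theta=\deg\alpha^*\Theta,\qquad\cL=(1\times\alpha)^*\cP,\qquad R^i(\cK)=R^i\mathrm{pr}_{Z*}(\cK\otimes\cL).
\]
The bundle $\cL$ has degree zero on the fibres of both projections, and $\cL^2=-2\theta$.

\begin{lemma}\label{degrees}
\begin{enumerate}
\item For each $i$, the set $\{L\in J:\dim\HH^1(\cK\otimes L)\ge i\}$ is closed. The sum of the degrees of its irreducible components is at most $g!\,(\rho(\cK)+1)^g$.
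\item Every coherent quotient of $R^1(\cK)$ has degree at least $-\rho(\cK)\theta$.
\item If $T'$ is a line bundle of degree at most $t$, every nonzero subsheaf of $R^0(F^m_*T')$ has degree at most $-p^m\theta/(gt)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $C$ is a smooth curve, $\cK$ is a direct sum of shifts of vector bundles and torsion sheaves. The transform of a torsion sheaf is a successive extension of numerically trivial line bundles.

Let $\cG$ be a vector bundle of rank $\rho$, and let $B$ be a reduced divisor of large degree. Evaluation along $B$ gives a map
\[
\mathcal A=\mathrm{pr}_{J*}(\cG(B)\otimes\cP)\longrightarrow\mathcal B
\]
of vector bundles that computes $R\,\mathrm{pr}_{J*}(\cG\otimes\cP)$, compatibly with base change. Here $\mathcal B$ is a direct sum of numerically trivial line bundles, and $\det\mathcal A\equiv-\rho\Theta$ by Grothendieck--Riemann--Roch. Evaluation at enough further points makes $\mathcal A$ a subbundle of another such direct sum $\mathcal B'$.

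(1) Let $\cG$ be the locally free part of $\mathcal H^0(\cK)\oplus\mathcal H^1(\cK)$. By Riemann--Roch, $\dim\HH^1(\cK\otimes L)-h^0(\cG\otimes L)$ is constant. We may assume $\rho\ge1$. The map $\mathcal A\to\mathcal B$ has rank at least $j$ at $L$ exactly when some maximal minor of $\mathcal A\to\mathcal B\oplus\mathcal B'$, using at least $j$ rows from $\mathcal B$, is nonzero at $L$. So our set is the common zero locus of sections of line bundles numerically equivalent to $\rho\Theta$.

Start with $J$, and repeatedly cut any component not contained in this locus by a section that does not vanish on it. The sum of $\rho^{\dim Y}\deg Y$ over the resulting varieties $Y$ never increases, and it starts at $g!\rho^g$. Every component of the locus occurs at the end.

(2) The bounds add over direct summands of $\cK$. On $Z$, a successive extension of line bundles of degree zero has only quotients of degree $\ge0$ and subsheaves of degree $\le0$. This handles torsion sheaves, and also $R^1(\cG)$, which is a quotient of $\alpha^*\mathcal B$. The sheaf $R^0(\cG)$ is the kernel of $\alpha^*\mathcal A\to\alpha^*\mathcal B$, so it has degree at least $-\rho\theta$. Its subsheaves have degree $\le0$, because it embeds in $\alpha^*\mathcal B'$. So its quotients have degree at least $-\rho\theta$.

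(3) View $F^m$ as a $k$-morphism of degree $p^m$ from a Frobenius twist of $C$ to $C$. Pulling back $\cL$ multiplies its self-intersection by $p^m$. By the projection formula, we may therefore assume $m=0$.

Let $\cI\subset R^0(T')$ be nonzero. If its rank exceeds one, evaluation at a general point of $C$ is a nonzero map from $\cI$ to a line bundle of degree zero. The kernel has rank one less and degree at least $\deg\cI$. So we may assume that $\cI$ is a line bundle.

Let $\xi$ and $\eta$ be the classes of $\{\mathrm{pt}\}\times Z$ and $C\times\{\mathrm{pt}\}$. The class $(\deg T')\xi+\cL-(\deg\cI)\eta$ is effective. The class $gt^2\xi+t\cL+\theta\eta$ is nef, since for one choice of sign it is the pullback of $\Theta$ under $(x,z)\mapsto t[x-x_0]\pm\alpha(z)$. Intersecting the two classes gives
\[
0\le(\deg T')\theta-2t\theta-gt^2\deg\cI\le-t\theta-gt^2\deg\cI.\qedhere
\]
\end{proof}

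\subsection{Chains in families}
Assume that there is no small divisor. We will show that at most $n^{1/2+o(1)}$ generators are visible at $m$ without dropping at $m$. This will finish the proof of Proposition~\ref{key}. Note that $p^m=n^{o(1)}$.

Partition $[0,1)^S$ into half-open boxes of side $p^{-m-1}$, and sort the elements of $\Gamma$ by the box containing their fractional part. There are $n^{o(1)}$ boxes, so we may work in a single box that contains a generator. Let $D$ represent such a generator. If $S=\emptyset$, take $D=0$ instead. Put $D_j=\fl{p^jD}$ as before.

If $[D']$ lies in the box, then $B=\fl{D'}-\fl D$ has degree zero, and
\begin{equation}\label{twist}
\fl{p^jD'}=D_j+p^jB\qquad(1\le j\le m).
\end{equation}
The map $[D']\mapsto\cO(B)\in\Pic^0(C)$ is injective on the box. Indeed, the fractional parts of two distinct elements with the same image would differ by a small divisor, since $s/p\le\eps$. If $g=0$ we are done, so assume $g\ge1$.

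For $1\le j\le m$, let $\cK_j$ be the mapping fibre of the $\cO_C$-linear map of complexes
\[
\bigoplus_{i=1}^jF^i_*\check\cF(D_i)\longrightarrow\bigoplus_{i=2}^jF^i_*\check\cR(D_i),\qquad(y_i)\longmapsto(\iota y_i-\varphi y_{i-1}).
\]
Then $\cK_1\simeq F_*\cF(D_1)$, and there are exact triangles
\begin{equation}\label{triangle}
\cK_j\to\cK_{j-1}\to F^j_*Q(D_j).
\end{equation}
In particular $\cK_j\in D^b_{\mathrm{coh}}(C)$ and $\rho(\cK_j)\le4hp^j$. Applying $\mu$ to the last component gives a morphism
\[
\mu_m:\cK_m\to F^m_*T(D_m)^{\oplus a}[-1].
\]

Call $L\in J$ \emph{regular} if $H^0(Q(D_j)\otimes L^{p^j})=0$ for $1\le j\le m$. Every $L$ is regular in case (N). The same is true in case (C) with $S\ne\emptyset$, since then $\deg D_j<0$. In case (C) with $S=\emptyset$, irregular points are $p^m$-torsion points.

Put $V_j(L)=\HH^1(\cK_j\otimes L)$. For regular $L$ these spaces decrease with $j$, by \eqref{triangle}, and have dimension at most $r$. If $L$ comes from a nonzero class $[D']$, then \eqref{twist} and the projection formula identify $V_j(L)$ with $V_j(D')$, up to a Frobenius twist of scalars. Indeed, $V_j(L)$ surjects onto the space of chains and injects into $V_1(L)$.

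Let $X\subset J$ be the set of regular $L$ such that $V_m(L)=V_{m-1}(L)$ and $\mu_m$ is nonzero on $V_m(L)$. We must count the points of $X$ that come from $\Gamma$. The set $X$ is the union, for $1\le i\le r$, of the sets defined by
\[
\dim V_m(L)\ge i,\qquad\dim V_{m-1}(L)\le i,\qquad\dim\ker\mu_m<i,\qquad L\text{ regular}.
\]
The last three conditions are open by semicontinuity; note that $\ker\mu_m$ is $\HH^1$ of the mapping fibre of $\mu_m$, twisted by $L$. By Lemma~\ref{degrees}(1), the sum of the degrees of the components of $\overline X$ is $n^{o(1)}$.

\begin{lemma}\label{nocurve}
Let $Z_0\subset J$ be an irreducible closed curve with all but finitely many of its points in $X$. Then $Z_0$ contains an irregular point, and $Z_0$ is not an abelian subvariety.
\end{lemma}

\begin{proof}
Let $Z$ be the normalization of $Z_0$. The sheaf $R^0(F^m_*Q(D_m))$ is torsion-free and generically zero, hence zero. So \eqref{triangle} gives an exact sequence
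\begin{equation}\label{family}
0\to R^1(\cK_m)\to R^1(\cK_{m-1})\to R^1(F^m_*Q(D_m)).
\end{equation}
By the definition of $X$, the inclusion in \eqref{family} is generically an isomorphism, and some component of $\mu_m$ is a nonzero map
\[
\nu:R^1(\cK_m)\to R^0(F^m_*T(D_m)).
\]
For large $n$ we have $p>5ght$. By Lemma~\ref{degrees}(3), every nonzero subsheaf of the target then has degree less than $-5hp^{m-1}\theta$. By Lemma~\ref{degrees}(2), every quotient of $R^1(\cK_{m-1})$ has degree at least $-4hp^{m-1}\theta$. It follows that
\begin{equation}\label{obstruct}
\begin{gathered}
\nu\text{ does not extend to }R^1(\cK_{m-1}),\\
\operatorname{length}\bigl(R^1(\cK_{m-1})/R^1(\cK_m)\bigr)>hp^{m-1}\theta.
\end{gathered}
\end{equation}

If every point of $Z_0$ is regular, the last term of \eqref{family} is locally free. Then $R^1(\cK_m)=R^1(\cK_{m-1})$, contradicting \eqref{obstruct}. So $Z_0$ contains an irregular point. In particular we are in case (C), with $S=\emptyset$ and $D=0$. Suppose that $Z_0=Z$ is an abelian subvariety.

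\emph{Suppose $p\mid\theta$.} Near a point where the pullback of $\cL$ by $F^m$ is trivial on the fibre, the derived direct image of this pullback is represented by a map $\cO_Z\to\cO_Z^g$. The zero scheme of that map is the scheme where the pullback is fibrewise trivial. Globally, this scheme is the kernel of the $m$-fold Verschiebung of $Z$, of order $p^m$. Hence the torsion of $R^1(F^m_*Q)$ has length at most $hp^m\le hp^{m-1}\theta$. This contradicts \eqref{family} and \eqref{obstruct}.

\emph{Suppose $p\nmid\theta$.} The bundle $\cL$ is pulled back from the Poincar\'e bundle on $Z^\vee\times Z$ by a map $f:C\to Z^\vee$. Comparing self-intersections gives $\deg f=\theta$. The trace therefore splits $f_*\Omega_C^\bullet$ as the direct sum of $\Omega^\bullet_{Z^\vee}$ and a trace-zero complex. Since $(H,\nabla,E)$ is constant, this splits $R^i(F^m_*\cF)$, $R^i(F^m_*\cR)$ and $R^i(F^m_*Q)$ compatibly.

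The summands coming from $Z^\vee$ are generically zero, since a nontrivial line bundle of degree zero on an elliptic curve has no cohomology. The trace-zero part of $f_*\cO_C$ has no sections after any twist of degree zero, because $f^*:Z\to J$ is injective. So the trace-zero summand of $R^1(F^m_*Q)$ is locally free.

Now take the trace-zero component of $\varphi:R^1(\cK_{m-1})\to R^1(F^m_*\cR)$. Its composite with the map to that locally free summand is generically zero, hence zero. It therefore lifts uniquely to the trace-zero summand of $R^1(F^m_*\cF)$. Composing the lift with $\mu$ extends $\nu$ to $R^1(\cK_{m-1})$, which contradicts \eqref{obstruct}.
\end{proof}

If there are no irregular points, Lemma~\ref{nocurve} shows that $X$ is finite. It then has $n^{o(1)}$ points, and we are done.

Otherwise $S=\emptyset$, and $\Gamma$ is a subgroup of $J(k)$. A component of $\overline X$ of dimension at least two would contain a complete curve that lies generically in $X$ and avoids the finitely many irregular points. So every component is a point or a curve.

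Let $Z_0$ be a component of dimension one and degree $\theta$, and suppose that $Y=Z_0\cap\Gamma$ is nonempty. Then $Z_0$ contains both a point of order prime to $p$ and a $p^m$-torsion point. If it were a translate of an abelian subvariety, it would contain $0$, contrary to Lemma~\ref{nocurve}. So it is not such a translate.

Since $3\Theta$ is very ample, two distinct translates of $Z_0$ meet in at most $9\theta^2$ points. The stabilizer of $Z_0$ lies in every $Z_0-z$ with $z\in Z_0$, and these curves are not all equal. So the stabilizer also has at most $9\theta^2$ points. Therefore
\[
|Y|^2=\sum_{\gamma\in\Gamma}|Y\cap(Y+\gamma)|\le9\theta^2|Y|+9\theta^2n\le18\theta^2n.
\]
Summing over the components gives $|X\cap\Gamma|\le n^{1/2+o(1)}$. This completes the proofs of Proposition~\ref{key} and Theorem~\ref{count}.\qed

\section{From crystalline classes to chains}\label{crystals}

Let $W=W(k)$, with Frobenius $\sigma$.

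\begin{lemma}\label{embed}
Let $R\subset\CC$ be a finitely generated ring. For every sufficiently large $p$, some isomorphism $\CC\simeq\overline{W[1/p]}$ carries $R$ into $W$.
\end{lemma}

\begin{proof}
After localizing, $R$ is \'etale over a polynomial ring over $\ZZ$. For large $p$ it has a $k$-point. Lift the coordinates of this point to algebraically independent elements of $W$. Hensel's lemma gives a homomorphism $R\to W$. It is injective because $R$ is a domain algebraic over the polynomial ring. It extends to an isomorphism of the two algebraically closed fields, both of which have the cardinality of the continuum.
\end{proof}

We use the lemma as follows. We spread out finitely many objects and identities over a fixed $R$, and so obtain them over $W$ for every large $p$. In particular $(C,S)$ gives a smooth proper curve $\cC/W$ with an \'etale divisor $\mathcal S$.

Let $C'\to C$ be a connected cyclic cover, unramified outside $S$, with group $G$ of order $n$ prime to $p$. By \cite[XIII]{SGA}, it extends to a tame cover $\pi:\cC'\to\cC$, where $\cC'$ is smooth over $W$. The special fibre is connected and has the same ramification indices. The map $\pi$ is log \'etale. We identify $n$-th roots of unity in $\CC$, $W$ and $k$, and write $e_\chi\in W[G]$ for the idempotent of a character $\chi$.

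For each $\chi$, choose a nonzero $\chi$-eigenfunction $z$ on $\cC'_k$, and put $D=\frac1n\operatorname{div}(z^n)$, a $\QQ$-divisor on $\cC_k$. The map $\chi\mapsto[D]$ identifies the character group of $G$ with a group $\Gamma$ as in Section~\ref{chains}. Faithful characters correspond to generators. The $\chi^{p^j}$-part of $\pi_*\cO_{\cC'_k}$ is $z^{p^j}\cO(D_j)$.

Let $p\ge3$. Let $(H,\nabla,\Phi)$ be a locally free logarithmic $F$-crystal on $(\cC,\mathcal S)$, as in \cite{Fal,Kat}. Let $E\subset H$ be a subbundle with $\Phi(E)\subset pH$ for every local logarithmic lift of Frobenius. Define $\cF\subset\cR$ over $W$ as before.

We recall the \v Cech description of Frobenius. Cover the formal completion of $\cC$ by two affine opens, such that on their intersection $\Omega$ has a basis $dy/y$ with $y$ a unit. Choose logarithmic Frobenius lifts $F_1,F_2$ on the two opens. They give semilinear endomorphisms $\Phi_1,\Phi_2$ of $\cR$. On the intersection, Taylor's formula gives $\Phi_2-\Phi_1=\nabla\kappa+\kappa\nabla$, where
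\[
\kappa(x\,dy/y)=\sum_{i\ge1}\frac{\lambda^i}{i!}\,\Phi_1\bigl(\nabla_{y\,d/dy}^{\,i-1}x\bigr),\qquad\lambda=\log(F_2^*y/F_1^*y)\in p\cO.
\]
Frobenius acts on \v Cech cochains of total degrees $0,1,2$ by
\begin{gather*}
(x_1,x_2)\mapsto(\Phi_1x_1,\Phi_2x_2),\\
(x_{12};\omega_1,\omega_2)\mapsto(\Phi_2x_{12}+\kappa\omega_1;\Phi_1\omega_1,\Phi_2\omega_2),\qquad\omega_{12}\mapsto\Phi_2\omega_{12}.
\end{gather*}
On $\check\cF$ all these expressions are divisible by $p$. Dividing by $p$ gives $\varphi:\check\cF\to\check\cR$. Modulo $p$, only the term $i=1$ of $\kappa/p$ survives. So the reduction of $\varphi$ is $p$-linear on each term, as required in Section~\ref{chains}.

The $F_i$ lift uniquely to $\cC'$, and the lifts commute with $G$. Let $\mathbf F$ and $\mathbf R$ be the groups $\HH^1$ of the corresponding complexes for $\pi^*E\subset\pi^*H$ on $\cC'$. The same formulas define $\varphi:\mathbf F\to\mathbf R$. This map takes the $\chi$-part to the $\chi^p$-part, and $p\varphi=\Phi\iota$, where $\Phi$ is the crystalline Frobenius of $\mathbf R$. In characteristic $p$ we have $d(z^{p^j})=0$ for $j\ge1$, and $\varphi(z^{p^j}x)=z^{p^{j+1}}\varphi(x)$. This proves the following.

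\begin{lemma}\label{reduce}
Let $\chi\ne1$. Suppose that elements $v_j\in e_{\chi^{p^j}}\mathbf F$, for $j\ge1$, satisfy $\varphi v_j=\iota v_{j+1}$. Then their reductions modulo $p$, divided by $z^{p^j}$, form an infinite chain at $D$.\qed
\end{lemma}

Below, $\phi(n)$ denotes Euler's function and $\ell=\log n$. Recall that $\phi(n)\gg n/\log\ell$. Also, $n$ has $O(\ell)$ prime factors. So by Chebotarev's theorem, for large $n$ there is a prime $p\nmid n$ in $[\ell^2,2\ell^2]$ that splits completely in any number field fixed in advance.

\section{Proof of Theorem \ref{B}}

Since $S$ has finitely many subsets, we may assume that $C'\to C$ is ramified at every point of $S$. Let $n$ be large. Choose $p\nmid n$ in $[\ell^2,2\ell^2]$, and a model over $W$ as above. Suppose that the primitive part has an abelian subvariety of dimension $d$, with $1\le d\le\ell^{1/4}$. It is cut out by an idempotent of $\End(\Jac C')\otimes\QQ$ supported on the primitive part.

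Because $\cC'$ is smooth and $k$ is algebraically closed, the Galois group of $W[1/p]$ acts trivially on the prime-to-$p$ Tate modules of the Jacobian. So all its endomorphisms are defined over $W$. The idempotent therefore cuts out a saturated sublattice
\[
M_0\subset H^1_{\mathrm{dR}}(\cC'/W)
\]
of rank $2d$. It is stable under the crystalline Frobenius $\Psi$, and $M_0/\Psi M_0$ has length $d$. The submodule $M^1=M_0\cap H^0(\Omega^1_{\cC'})$ is saturated of rank $d$. The map $\Psi_1=\Psi/p$ is integral on $H^0(\Omega^1_{\cC'})$, so it takes $M^1$ into $M_0$.

We replace $M_0$ by a lattice generated by $M^1$. Put
\[
M'=\sum_{i\ge0}\Psi^i\Psi_1M^1,\qquad M=M^1+M'.
\]
Then $\Psi M\subset M'=\Psi(M+p^{-1}M^1)\subset M$. The quotient $M'/\Psi M$ has length $d$, because $M^1$ is saturated. The length of $M/\Psi M$ is the sum of the slopes of $M[1/p]$. This is at most $d$, since the slopes of $M_0[1/p]$ are nonnegative and sum to $d$. Hence $M=M'$. Applying Nakayama's lemma to $M/pM$, which has dimension at most $2d$, we obtain
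\begin{equation}\label{generate}
M=\Psi(M+p^{-1}M^1)=\sum_{0\le i<2d}\Psi^i\Psi_1M^1.
\end{equation}

Take the constant data $H=M^\vee\otimes\cO$ and $E=(M^1)^\perp\otimes\cO$. For $\lambda\in M^\vee$ put $\Phi(\lambda)=p\,\sigma\circ\lambda\circ\Psi^{-1}$. By \eqref{generate}, this is an $F$-crystal with $\Phi(E)\subset pH$. Its reduction, with $\mu$ the projection, satisfies (C). We have $h\le2d$ and $r=O(d)$.

Here $\mathbf R$ is the torsion-free module of homomorphisms from $M$ to the logarithmic $H^1_{\mathrm{dR}}$ of $\cC'$. On nontrivial eigenspaces, $\mathbf F$ consists of those $u$ that send $M^1$ to classes of global logarithmic forms. We have $\varphi(u)=\Psi u\Psi^{-1}$ and $\mu(u)=u|_{M^1}$.

Let $\Sigma$ be the set of faithful $\chi$ with $e_\chi M^1\ne0$. The space $M_0\otimes\CC$ comes from a nonzero rational Hodge substructure of the primitive part. By Galois conjugation, it has nonzero projection to every faithful eigenspace. It is the sum of $M^1\otimes\CC$ and its complex conjugate. So for each faithful $\chi$, either $\chi$ or $\chi^{-1}$ lies in $\Sigma$. Thus $|\Sigma|\ge\phi(n)/2$.

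Fix $\chi\in\Sigma$. Divide the maps $e_{\chi^{p^j}}:M\to H^1_{\mathrm{dR}}(\cC'/W)$ by the largest power of $p$ that divides all of them, and call the results $u_j$. This sequence is periodic and is not identically zero modulo $p$. It satisfies $u_{j+1}\Psi=\Psi u_j$, and $u_j(M^1)\subset H^0(\Omega^1_{\cC'})$. By Lemma~\ref{reduce}, it gives an infinite chain.

Suppose that $u_j|_{M^1}\equiv0\pmod p$ for the $2d$ indices $j_0-2d\le j<j_0$. For $x\in M^1$ and $0\le i<2d$ we then have
\[
u_{j_0}(\Psi^i\Psi_1x)=\Psi^i\Psi_1u_{j_0-i-1}(x)\equiv0\pmod p.
\]
By \eqref{generate}, $u_{j_0}\equiv0$. By induction all later $u_j$ vanish modulo $p$, which contradicts periodicity. So $\chi$ is visible at one or more of any $2d$ consecutive indices.

The number of pairs counted in Theorem~\ref{count} is therefore
\[
\gg\phi(n)\,\ell^{0.9}/d\gg n\,\ell^{0.65}/\log\ell.
\]
For large $n$ this contradicts that theorem.\qed

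\section{Proof of Theorem \ref{A}}\label{proofA}

\subsection{Reductions}
Assertion (1) says that $\Gal(\Kab/K)$ acts on $A(\Kab)\otimes\QQ$ through a finite quotient. To prove this, we may replace $K$ by a finite extension and $S$ by any finite set containing its preimage. We may also work up to isogeny and treat each factor separately. So assume that $A$ is geometrically simple, and either constant or non-isotrivial.

The Galois group is topologically finitely generated, so it has finitely many characters of each order. It therefore suffices to prove the following statement.
\begin{itemize}
\item[$(*)$] If $C'\to C$ is a connected cyclic cover of sufficiently large degree $n$, unramified outside $S$, with function field $K'$, then no faithful character occurs in $A(K')\otimes\CC$.
\end{itemize}
For constant $A$ we have $A(K')/A(\CC)=\Hom(\Jac C',A)$, and $(*)$ follows from Theorem~\ref{B}.

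Assume now that $A$ is non-isotrivial. By semistable reduction \cite{KKMS}, we may assume that $S\ne\emptyset$ and that $A^\vee$ has a projective model $f:\mathcal X\to C$ with the following properties. The variety $\mathcal X$ is smooth, $f$ is an abelian scheme over $U=C\setminus S$, and the fibres over $S$ are reduced divisors with simple normal crossings.

\subsection{The bundle $H$ and the map $\mu$}
Let $\VV=R^1f_*\QQ$ on $U$. This local system is semisimple \cite[4.2.6]{D71}. By \cite[1.13]{D87}, each isotypic component of $\VV_\CC$ is a complex variation of Hodge structure of the form $\mathbb W\otimes I$, where $\mathbb W$ is an irreducible polarizable variation and $I$ is a constant complex Hodge structure.

In particular, the centre $\mathfrak Z$ of the endomorphism algebra of the local system $\VV$ preserves the Hodge decomposition. So it acts on $A$ up to isogeny \cite[4.4.3]{D71}. Since $A$ is simple, $\mathfrak Z$ is a number field. The isotypic components are the eigenspaces $\VV_\tau$ for the embeddings $\tau:\mathfrak Z\to\CC$. Let $e_\tau$ denote the corresponding idempotents.

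As $A$ is not isotrivial, we can fix $\tau$ such that the Kodaira--Spencer map of $\VV_\tau=\mathbb W\otimes I$ is nonzero. Then $\mathbb W$ has two Hodge types, so $I$ has only one. Thus $\VV_\tau$ is a direct sum of copies of one irreducible variation, in which both types $(1,0)$ and $(0,1)$ occur.

Let $H=e_\tau R^1f_*\Omega^\bullet_{\mathcal X/C}(\log)$ with its Gauss--Manin connection, and let $E$ be its Hodge subbundle. This is the canonical extension of $\VV_\tau$, and its residues are nilpotent \cite{Ste}. It has two further properties.
\begin{enumerate}
\item[(i)] The generic fibre $E_K$ contains no nonzero $\nabla$-stable subspace. Indeed, such a subspace would come from a local subsystem $\mathbb W\otimes I'$, which has both Hodge types.
\item[(ii)] $H^0(Q\otimes L)=0$ whenever $\deg L\le0$. Indeed, by Simpson \cite{Sim}, the logarithmic Higgs bundle $E\oplus Q$ is a sum of copies of a stable Higgs bundle of degree zero and rank at least two. A line subsheaf of $Q$ is killed by the Higgs field, so it has negative degree.
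\end{enumerate}

We next construct a differential operator $\Lambda:(H\otimes\Omega)_K\to E_K$ with
\begin{equation}\label{inverse}
\Lambda\nabla=1\quad\text{on }E_K.
\end{equation}
Put $E_0=E_K$ and $E_{j+1}=\{e\in E_j:\nabla e\in E_j\otimes\Omega\}$. These are $K$-subspaces, and by (i) they decrease to zero. The connection induces a $K$-linear injection $E_j/E_{j+1}\to(H_K/E_j)\otimes\Omega$. So there is a $K$-linear map $\lambda_j:(H\otimes\Omega)_K\to E_j$ with $(1-\lambda_j\nabla)E_j\subset E_{j+1}$. The composite of the operators $1-\lambda_j\nabla$ vanishes on $E_K$ and has the form $1-\Lambda\nabla$. This gives \eqref{inverse}.

Put $\mu=1-\nabla\Lambda$; it kills $\nabla E_K$. Locally, $\Lambda$ and $\mu$ are polynomials in $\nabla_\partial$ with rational coefficients, where $\partial$ generates $\Omega^\vee$. Choose an effective divisor $B_0$ that bounds the poles of the coefficients of both operators. Also choose an embedding $(H\otimes\Omega)(B_0)\subset T^{\oplus h}$ for some line bundle $T$.

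\subsection{Reduction modulo $p$}
Spread out all these data and identities over a finitely generated ring $R\subset\CC$. Include the action of an order $\mathfrak o\subset\mathfrak Z$, and arrange that $e_\tau\in\mathfrak o\otimes R$. We may assume that the relative logarithmic Hodge and de Rham cohomology sheaves of $f$ are locally free and commute with base change. By semicontinuity and properness of $\Pic^0$, we may assume that (ii) holds in every geometric fibre. The inequality
\[
\dim\HH^1(\cF(B))\le h^1(E(B))+h^0((H\otimes\Omega)(B))
\]
gives a bound $r$ that is independent of the fibre.

Suppose that $(*)$ fails for a large $n$. Choose $p\nmid n$ in $[\ell^2,2\ell^2]$, completely split in $\mathfrak Z$, and apply Lemma~\ref{embed}.

We use two standard properties of logarithmic crystalline cohomology for proper log smooth families \cite{Fal,HK,Kat}. First, it is computed by the logarithmic de Rham complex of a lifting. Second, Frobenius acts on it functorially and compatibly with the Leray spectral sequence. In particular $R^1f_*\Omega^\bullet_{\mathcal X/\cC}(\log)$ is a logarithmic $F$-crystal. Frobenius is divisible by $p$ on its Hodge subbundle, since it kills differentials modulo $p$.

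As $p$ splits completely, $e_\tau$ lies in $\mathfrak o\otimes\ZZ_p$, so it commutes with Frobenius. Hence $(H,E)$ is as in Section~\ref{crystals}. Its reduction, together with $\mu$, satisfies the assumptions of Section~\ref{chains} in case (N). The numbers $g,s,t,h,r$ are independent of $n$.

\begin{lemma}\label{inject}
For each $m\ge1$, the map $\mu$ is injective on $\HH^1(\cF(D_m))$ for all but $O(n/p)$ classes $[D]\in\Gamma$, uniformly in $m$.
\end{lemma}

\begin{proof}
By \eqref{inverse}, the differential of $\cF(D_m)$ is injective. So $\HH^1(\cF(D_m))$ is the space of global sections of its cokernel. A section killed by $\mu$ is locally represented by some $\omega=\nabla e$, where $e=\Lambda\omega$ is a section of $E(D_m+B_0)$.

If the section is nonzero at $P$, then $e$ has pole order exactly $(D_m)_P+i$ for some $1\le i\le\deg B_0$. The leading term of $\nabla e$ must cancel. Since the residue is nilpotent, this forces $(D_m)_P+i\equiv0\pmod p$. For large $p$, this is impossible if $P\notin S$. If $P\in S$, it implies $0<\|p^{m-1}D_P\|\le(\deg B_0)/p$. Now apply Lemma~\ref{bohr}.
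\end{proof}

\subsection{The classes of points}
Let $Y=\mathcal X\times_{\cC}\cC'$. It is proper and log smooth over $W$, with local equations $x_1\cdots x_j=y^e$. A toric resolution \cite{KKMS,Kat2} gives a smooth proper $W$-scheme $\widetilde Y$. It has the same logarithmic de Rham cohomology as $Y$, and the same cohomology of $\cO$. Let $U'\subset C'$ be the preimage of $U$, and let $Y^\circ$ be the part of $Y_\CC$ over $U'$.

A point $x\in A(K')$ defines a line bundle on $Y^\circ$ that is algebraically trivial on the fibres. Since $U'$ is affine, its Chern class lies in the subspace
\[
H^1(U',\VV(1))\subset H^2(Y^\circ,\QQ(1)).
\]
This defines a $\mathfrak Z[G]$-linear map $c:A(K')\otimes\QQ\to H^1(U',\VV(1))$.

The map $c$ is injective. Indeed, suppose that $c(x)=0$, and extend the line bundle to $\widetilde Y_\CC$. Its Chern class is then a rational combination of boundary divisors. So a multiple of $x$ is the restriction of a point of $\Pic^0(\widetilde Y_\CC)$. But restriction is a homomorphism from a constant abelian variety to $A_{K'}$, and is therefore zero.

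Regard $e_\tau c(x)$ as a de Rham class. We claim that
\begin{equation}\label{fixed}
e_\tau c(x)=\iota v\quad\text{for some }v\in\mathbf F[1/p]\text{ with }\varphi v=\iota v.
\end{equation}
By smooth proper base change, the Galois group of $W[1/p]$ acts trivially on the prime-to-$p$ \'etale cohomology of the geometric generic fibre of $\widetilde Y$. It therefore acts trivially on the rational N\'eron--Severi group. Summing the conjugates of a divisor, we find that a positive multiple of $c(x)$ is the class of a line bundle on $\widetilde Y$ over $W$. Such a class satisfies $\Phi c_1=pc_1$ \cite[\S3]{BO}, and it maps to zero in $H^2(Y,\cO)$.

Since $\cC'$ has coherent cohomological dimension one, $H^1(\cC',\pi^*R^1f_*\cO)$ injects into $H^2(Y,\cO)$. The Leray spectral sequences are compatible with Frobenius and with the map from the de Rham complex to $\cO$. So $e_\tau c(x)$ is an element of $\mathbf R[1/p]$ that is fixed by $\Phi/p$ and maps to zero in $H^1(\pi^*Q)[1/p]$. This proves \eqref{fixed}.

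On $\cC'_k$ we have $H^0(\pi^*Q)=0$, by (ii) applied to each eigenspace. A global horizontal section of $\pi^*H$ therefore lies in $\pi^*E$, and it vanishes by \eqref{inverse}. Hence $\HH^0$ of both complexes vanishes modulo $p$. It follows that $\mathbf F$ and $\mathbf R$ are torsion-free. Also, $\mathbf F/p\mathbf F$ injects into $\HH^1$ of the reduced complex.

\subsection{End of the proof of (1)}
By assumption, the faithful part of $A(K')\otimes\QQ$ is a nonzero $\mathfrak Z$-vector space. So some faithful character occurs in its $\tau$-eigenspace, and so do all conjugates of that character over $\tau(\mathfrak Z)$. These characters form a set $\Sigma$ with
\[
|\Sigma|\ge\phi(n)/[\mathfrak Z:\QQ].
\]

Fix $\chi\in\Sigma$. Since $c$ is injective, there is a $v$ as in \eqref{fixed} with $e_\chi v\ne0$. Multiply the periodic sequence $v_j=e_{\chi^{p^j}}v$ by a power of $p$, so that all its terms lie in $\mathbf F$ and not all lie in $p\mathbf F$. As $\mathbf R$ is torsion-free, we still have $\varphi v_j=\iota v_{j+1}$. By Lemma~\ref{reduce}, the reductions give an infinite chain. If one term of the chain were zero, all later terms would be zero, contrary to periodicity. So every term is nonzero.

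By Lemma~\ref{inject}, for each $m$ at least $|\Sigma|-O(n/p)\gg n/\log\ell$ generators are visible at $m$. Theorem~\ref{count} now gives
\[
n\,\ell^{0.9}/\log\ell\ll n\,\ell^{0.6},
\]
which is false for large $n$. This proves $(*)$, and with it assertion (1).

\subsection{Proof of (2)}
Return to the original $A$, $K$ and $S$. Choose a dense open $U_0\subset C\setminus S$ over which $A$ has good reduction. Let $\VV_\ZZ$ be the local system of first homology groups of the fibres, and let $\Pi$ be the kernel of $\pi_1(U_0)\to H_1(C\setminus S,\ZZ)$.

The local system $\VV_\QQ^\Pi$ has abelian monodromy. The identity component of the algebraic monodromy group of $\VV_\QQ$ is semisimple \cite[4.2.9]{D71}, so the monodromy of $\VV_\QQ^\Pi$ is finite. Thus $\VV_\QQ^\Pi$ becomes constant over a finite subextension of $\Kab$. By the theorem of the fixed part \cite[\S4.1]{D71} and the hypothesis on $A$, it is zero.

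So there are finitely many $g_i\in\Pi$ such that the map $(g_i-1)_i$ is injective on $\VV_\ZZ$. Its kernel on $\VV_\ZZ\otimes\QQ/\ZZ$ is finite and contains the torsion subgroup of $A(\Kab)$. Let $e$ be the order of that torsion subgroup, and take $L$ as in (1).

For $x\in A(\Kab)$ and $\gamma\in\Gal(\Kab/L)$, the point $\gamma x-x$ is torsion. Hence $ex\in A(L)$. So multiplication by $e$ maps $A(\Kab)$ into $A(L)$ with finite kernel. The $L/\CC$-trace of $A$ is zero, so $A(L)$ is finitely generated by the Lang--N\'eron theorem. Therefore $A(\Kab)$ is finitely generated.\qed

\begin{thebibliography}{99}
\bibitem{Aok} N. Aoki, \emph{Simple factors of the Jacobian of a Fermat curve and the Picard number of a product of Fermat curves}, Amer. J. Math. 113 (1991).
\bibitem{Ber} L. Berger, \emph{Elliptic curves with bounded ranks in function field towers}, arXiv:1105.6083.
\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
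\bibitem{BV} A. Buium and J. F. Voloch, \emph{Reduction of the Manin map modulo $p$}, J. reine angew. Math. 460 (1995).
\bibitem{CS} E. Costa and E. C. Sert\"oz, \emph{Effective obstruction to lifting Tate classes from positive characteristic}, arXiv:2003.11037.
\bibitem{D71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{D87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete Groups in Geometry and Analysis, Progr. Math. 67, 1987.
\bibitem{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
\bibitem{Dw} B. Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. 105 (1983).
\bibitem{Ell} J. Ellenberg, \emph{Selmer groups and Mordell--Weil groups of elliptic curves over towers of function fields}, Compos. Math. 142 (2006).
\bibitem{Fal} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.
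\bibitem{Fas} L. Fastenberg, \emph{Mordell--Weil groups in procyclic extensions of a function field}, Duke Math. J. 89 (1997).
\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, 1971.
\bibitem{HK} O. Hyodo and K. Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).
\bibitem{Kat} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.
\bibitem{Kat2} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).
\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. 339, 1973.
\bibitem{KR} N. Koblitz and D. Rohrlich, \emph{Simple factors in the Jacobian of a Fermat curve}, Canad. J. Math. 30 (1978).
\bibitem{Man} Yu. I. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).
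\bibitem{OU} T. Occhipinti and D. Ulmer, \emph{Low-dimensional factors of superelliptic Jacobians}, arXiv:1409.7029.
\bibitem{Ogg} A. P. Ogg, \emph{Cohomology of abelian varieties over function fields}, Ann. of Math. 76 (1962).
\bibitem{Pac} A. Pacheco, \emph{Selmer groups of abelian varieties in extensions of function fields}, arXiv:math/0601580.
\bibitem{Pal} A. P\'al, \emph{Hodge theory and the Mordell--Weil rank of elliptic curves over extensions of function fields}, arXiv:1212.0965.
\bibitem{PR} R. Pink and D. Roessler, \emph{A conjecture of Beauville and Catanese revisited}, Math. Ann. 330 (2004).
\bibitem{Shi} T. Shioda, \emph{An explicit algorithm for computing the Picard number of certain algebraic surfaces}, Amer. J. Math. 108 (1986).
\bibitem{Sil} J. H. Silverman, \emph{The rank of elliptic surfaces in unramified abelian towers}, J. reine angew. Math. 577 (2004).
\bibitem{Sim} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
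\bibitem{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem{Sti} P. Stiller, \emph{The Picard numbers of elliptic surfaces with many symmetries}, Pacific J. Math. 128 (1987).
\bibitem{U02} D. Ulmer, \emph{Elliptic curves with large rank over function fields}, Ann. of Math. 155 (2002).
\bibitem{U07} D. Ulmer, \emph{Jacobi sums, Fermat Jacobians, and ranks of abelian varieties over towers of function fields}, arXiv:math/0609716.
\bibitem{U13} D. Ulmer, \emph{On Mordell--Weil groups of Jacobians over function fields}, arXiv:1002.3310.
\end{thebibliography}
\end{document}
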